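\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ex}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\title[Random waves: sharpness via almost independence]
{Percolation of random waves:\\ Sharpness via almost independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The monochromatic random wave is the isotropic Gaussian solution $f$ of the Helmholtz equation in $\R^d$. We prove subcritical sharpness of the percolation transition for its excursion sets $\{f\ge\ell\}$. At every level above the critical one, connection probabilities decay exponentially if $d\ge4$, and faster than every stretched exponential if $d=3$. This solves a problem posed by Muirhead.

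More generally, we prove subcritical sharpness for every stationary Gaussian field on $\Z^d$, and every $C^2$-smooth one on $\R^d$, whose covariance decays like a sufficiently large negative power of the logarithm. No positivity, symmetry, white noise representation or finite-range decomposition is assumed. The main tool is a version, for connectivity events, of the almost independence theorem of Nazarov and Sodin.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{}
The \emph{monochromatic random wave} is the centred Gaussian function on $\R^d$ with the covariance
\[
\Ex\{f(x)f(y)\}=\int_{S^{d-1}}e^{{\rm i}\langle x-y,\lambda\rangle}\,{\rm d}\sigma(\lambda),
\]
where $\sigma$ is the uniform probability measure on the unit sphere. It is Berry's model for high-energy eigenfunctions of chaotic systems. Its covariance changes sign and decays only like $|x-y|^{-(d-1)/2}$. Since its spectral measure is singular, it is not a moving average of white noise.

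We work with a wider class of fields. Let $d\ge2$, and let $f$ be a centred stationary Gaussian field on $\Z^d$ or $\R^d$ with covariance $K(x)=\Ex\{f(0)f(x)\}$ and $K(0)=1$. In the continuous case we assume that $f$ is almost surely $C^2$. From now on, $|x|$ is the maximum norm, $B(a,r)=\{x\colon|x-a|\le r\}$, and $B_r=B(0,r)$. Our only other standing assumption is
\begin{equation}\label{eq:decay}
\kappa(r):=\sup_{|x|\ge r}|K(x)|=O\bigl((\log r)^{-100d}\bigr),\qquad r\to\infty .
\end{equation}

\subsection{Sharpness of the phase transition}
Let $\theta(\ell)$ be the probability that $B_1$ meets an unbounded component of $\{f\ge\ell\}$, where on a lattice we use nearest-neighbour connectivity. The critical level
\[
\ell_c=\sup\{\ell\colon\theta(\ell)>0\}
\]
is finite by a theorem of Muirhead \cite{M1}. For an integer $R$, let $p(R,\ell)$ be the probability that some component of $\{f\ge\ell\}$ meets both $B_R$ and $\partial B_{2R}$. If $\ell>\ell_c$, all components are bounded, but the definition says nothing about their size. \emph{Subcritical sharpness} is the statement that $p(R,\ell)$ tends to zero, and does so rapidly, for every $\ell>\ell_c$.

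For Bernoulli percolation, this is the theorem of Menshikov \cite{Men} and of Aizenman and Barsky \cite{AB}. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} proved it for the discrete Gaussian free field. Severo \cite{Se} treated a class of smooth fields with positive integrable correlations. Muirhead \cite{M2} treated fields with polynomially decaying correlations that split into a suitable sum of independent finite-range fields. For isotropic fields in the plane, Muirhead, Rivera and Vanneuville \cite{MRV} used duality to dispense with such a decomposition.

In \cite[Section~1.5]{M2}, Muirhead lists the remaining open cases: strongly correlated real-analytic fields, such as the Cauchy fields; the mollified continuum free field; and, as a harder problem still, monochromatic waves, which have no comparable decomposition even approximately. See \cite[Section~1.2]{CMN} for a recent account of what is known. The following theorem covers all these cases.

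\begin{theorem}\label{thm:main}
Suppose that \eqref{eq:decay} holds and $\ell>\ell_c$. Then there are $c,C>0$ such that
\[
p(R,\ell)\le Ce^{-c\log^2R},\qquad R\ge1 .
\]
If, moreover, $\kappa(r)=O(r^{-\alpha})$ with some $\alpha>0$, then for each $\beta\in(0,1]$ with $\beta<\alpha$ there are $c,C>0$ such that
\[
p(R,\ell)\le Ce^{-cR^\beta},\qquad R\ge1 .
\]
\end{theorem}

\begin{corollary}
Let $f$ be the monochromatic random wave, and let $\ell>\ell_c$. If $d\ge4$, then $p(R,\ell)$ decays exponentially. If $d=3$, then $p(R,\ell)=O(e^{-R^\beta})$ for every $\beta\in(0,1)$.
\end{corollary}

The estimates of Muirhead and Severo \cite{MS} show that, in general, one cannot take $\beta>\min(\alpha,1)$. Results on strongly correlated fields are often stated in terms of the auxiliary critical level $\inf\{\ell\colon p(R,\ell)\to0\}$; see \cite{MS,CMN}. By Theorem~\ref{thm:main}, this level equals $\ell_c$.

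\subsection{The density of the unbounded components}
The proof also gives a bound on the other side of $\ell_c$.

\begin{theorem}\label{thm:density}
Suppose that $\kappa(r)=O(r^{-\alpha})$ with some $\alpha>0$. Then there are $c>0$ and $A=A(d,\alpha)$ such that
\[
\theta(\ell)\ge c\,(\ell_c-\ell)^A,\qquad \ell_c-1\le\ell<\ell_c .
\]
\end{theorem}

For fields with a finite-range decomposition, such a bound, with a better exponent, is proved in \cite{M2}.

\subsection{Some questions}
We do not prove supercritical sharpness, that is, local uniqueness of the large component for all $\ell<\ell_c$. For the free field this is part of \cite{DGRS}. We have made no attempt to optimize the exponent $100d$ in \eqref{eq:decay}, and we do not know the exact rate of decay of $p(R,\ell)$ for the three-dimensional wave.

\subsection{Comparison with the Gaussian entire function}
Nazarov and Sodin \cite[Theorem~3.1]{NS}, extending their work with Volberg \cite{NSV}, showed that on well-separated sets the normalized Gaussian entire function is uniformly close to independent copies of itself. The central step, whose idea they attribute to Makarychev, is to add small independent Gaussian variables whose Gram matrix cancels the unwanted covariances. This is possible when the unwanted covariances have small row sums. For random waves the row sums are large, and only the individual entries are small.

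We keep the idea of correcting the Gram matrix by a small independent noise, but we only ask the noise to give each error a prescribed \emph{sign}. For an event built from increasing events by nested unions and intersections, these signs are enough to compare probabilities. The noise needed is small if the nesting is shallow, and connectivity among $N$ cells can be expressed with depth $O(\log N)$. As a result, changing all covariances by at most $\Delta$ costs a change of level of order $\sqrt{\Delta\log^3N}$.

The comparison under sign conditions goes back to Slepian, Gordon \cite{G} and Kahane \cite{Ka}. Quantitative versions for depths one and two are due to Chatterjee \cite{C1} and to Peccati and Turchi \cite{PT}. That shallow circuits cannot detect small covariances is also the theme of Raz and Tal \cite{RT}. The recursion we use for connectivity is Savitch's \cite{Sa}.

\subsection{Idea of the proof of Theorem~\ref{thm:main}}
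Suppose that the cube $B_r$ is unlikely to meet a component of diameter $n$. We have no control of $n$ in terms of $r$, and our aim is to arrive at the same statement with $n=r$.

In Section~\ref{sec:ai} we replace $f$, inside a cube $B_m$ with $m$ much larger than $r$, by a field glued from independent copies of $f$ on blocks of size $r$. We cannot do this up to the scale $n$, so in Section~\ref{sec:far} we show that resampling the field outside $B_m$ has little effect. There we use the principle that a threshold is concentrated when its location is spread out \cite{C2,MRV}. In Section~\ref{sec:sharp} we apply the decision tree method of Duminil-Copin, Raoufi and Tassion \cite{DRT} to the blocks. This makes the probability so small that we can enlarge $r$ by a bigger factor than $n$, and repeat.

\medskip
We write $X\lesssim Y$ for $X\le CY$. Up to Section~\ref{sec:gap}, the constants $c,C$ depend only on the law of $f$.

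\section{Almost independence}\label{sec:ai}

\subsection{Correcting the Gram matrix}
Let $V$ be a finite set. A set $A\subset\R^V$ is increasing if $x\in A$ and $y\ge x$ coordinatewise imply $y\in A$. Adding a number to a vector means adding it to each coordinate.

A \emph{formula} is a finite rooted tree in which each inner vertex is marked $\cap$ or $\cup$, and each leaf $v$ carries a closed increasing set $A_v\subset\R^V$ that depends only on the coordinates in some $I_v\subset V$. The sets $I_v$ may overlap. Performing the marked operations from the leaves to the root, we get a subset of $\R^V$. The \emph{depth} of the formula is the largest number of vertices on a path from the root to a leaf.

\begin{lemma}\label{lem:comp}
Let $E\subset\R^V$ be given by a formula of depth $D$ with $M$ leaves. Let $X,Y$ be centred Gaussian vectors in $\R^V$ whose covariance matrices differ by at most $\Delta$ in each entry. Suppose that $X|_{I_v}$ and $Y|_{I_v}$ have the same law for every leaf $v$. Then, for $t>0$,
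\[
\PP\{X\in E\}\le\PP\{Y+2t\in E\}+2M\exp\Bigl(-\frac{t^2}{4\Delta D}\Bigr).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
For a vertex $u$, put $\lambda(u)=\Delta$ if $u$ is marked $\cap$, $\lambda(u)=-\Delta$ if it is marked $\cup$, and $\lambda(u)=0$ if it is a leaf. Let $\mu(u)=\lambda(u)-\lambda(\text{parent of }u)$, with $\mu=\lambda$ at the root. Take standard Gaussian variables $Z_u$, independent of each other and of $X,Y$. For a leaf $v$, set
\[
\xi_v=\sum_{u\preceq v}\sqrt{\mu^-(u)}\,Z_u,\qquad
\zeta_v=\sum_{u\preceq v}\sqrt{\mu^+(u)}\,Z_u ,
\]
where $u$ runs over the path from the root to $v$, ends included, and $\mu^\pm$ are the positive and negative parts of $\mu$. These variables have variances at most $2\Delta D$. Moreover,
\[
\Ex\{\zeta_v\zeta_w\}-\Ex\{\xi_v\xi_w\}=\lambda(v\wedge w),
\]
where $v\wedge w$ is the last common vertex of the two paths. Give each leaf its own vectors $X^v=X|_{I_v}+\xi_v$ and $Y^v=Y|_{I_v}+\zeta_v$. Then the difference
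\begin{equation}\label{eq:signs}
\Ex\{Y^v_iY^w_j\}-\Ex\{X^v_iX^w_j\}
\end{equation}
vanishes if $v=w$, is non-negative if $v\wedge w$ is marked $\cap$, and is non-positive if $v\wedge w$ is marked $\cup$.

Given numbers $s_v\in[0,1]$ at the leaves, let $\Phi_v=s_v$. At an inner vertex $u$ with children $u'$, let $\Phi_u=\prod\Phi_{u'}$ for the mark $\cap$, and $\Phi_u=1-\prod(1-\Phi_{u'})$ for the mark $\cup$. Denote by $\Phi$ the value at the root. Every $\Phi_u$ is non-decreasing in each $s_v$. Also, $\Phi$ is an affine non-decreasing function of $\Phi_u$ whose coefficients do not involve the leaves below $u$. Taking $u=v\wedge w$, we see that for $v\ne w$ the derivative $\partial^2\Phi/\partial s_v\partial s_w$ is non-negative if $u$ is marked $\cap$, and non-positive if $u$ is marked $\cup$.

Let $\phi_v(x)=\int\mathbf 1_{A_v}(x+y)\varrho_v(y)\,{\rm d}y$, where $\varrho_v$ is a smooth probability density supported by $[0,\tau]^{I_v}$. The function $\phi_v$ is smooth and non-decreasing, with bounded derivatives. It tends to $\mathbf 1_{A_v}$ pointwise as $\tau\to0$, because $A_v$ is closed and increasing. Put $\Psi\bigl((x^v)_v\bigr)=\Phi\bigl((\phi_v(x^v+t))_v\bigr)$. The product of $\partial^2\Psi/\partial x_i^v\partial x_j^w$ and \eqref{eq:signs} is then always non-negative.

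For independent centred Gaussian vectors $X',Y'$ with covariance matrices $\Sigma^{X'},\Sigma^{Y'}$, integration by parts gives
\[
\frac{\rm d}{{\rm d}s}\,\Ex\Psi(W_s)
=\frac12\sum_{i,j}\bigl(\Sigma^{Y'}_{ij}-\Sigma^{X'}_{ij}\bigr)\,\Ex\,\partial_i\partial_j\Psi(W_s),
\]
where $W_s=\sqrt{1-s}\,X'+\sqrt s\,Y'$. Hence $\Ex\Psi((X^v)_v)\le\Ex\Psi((Y^v)_v)$. Letting $\tau\to0$, we find that the formula is at least as likely to be satisfied by the inputs $Y^v+t$ as by the inputs $X^v+t$.

If $X\in E$ and all $\xi_v\ge-t$, then the inputs $X^v+t$ satisfy the formula. If the inputs $Y^v+t$ satisfy it and all $\zeta_v\le t$, then $Y+2t\in E$. Each of the $2M$ exceptional events has probability at most $e^{-t^2/(4\Delta D)}$.
\end{proof}

\begin{corollary}\label{cor:dec}
Let $X$ be a centred Gaussian vector, and let $A_1,A_2$ be closed increasing sets depending on disjoint sets of coordinates $I_1,I_2$. If $|\Ex\{X_iX_j\}|\le\Delta$ for $i\in I_1$, $j\in I_2$, then
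\[
\PP\{X\in A_1\cap A_2\}\le\PP\{X+2t\in A_1\}\,\PP\{X+2t\in A_2\}+4e^{-t^2/(8\Delta)} .
\]
\end{corollary}

This is the case $D=M=2$, with $Y$ made of independent copies of $X|_{I_1}$ and $X|_{I_2}$. Muirhead \cite{M1} used a similar noise to prove this inequality with the error $C\Delta/t^2$.

\subsection{Thresholds}
Let $a\in\Z^d$, and let $r,n$ be positive integers. For a function $h$ on $\Z^d$, or a continuous function on $\R^d$, put
\[
T_{a,r,n}(h)=\sup_\gamma\,\min_\gamma h ,
\]
where $\gamma$ runs over the paths that meet $B(a,r)$ and have diameter at least $n$. Paths need not be simple. Restricting them to $B(a,r+n)$ does not change the supremum. Similarly, let $T^*_{a,r}(h)$ be the supremum over the paths from $B(a,r)$ to $\partial B(a,2r)$. It depends only on the values of $h$ in $B(a,2r)$, and $T^*_{a,r}\le T_{a,r,r}$. Both thresholds are non-decreasing and $1$-Lipschitz in the uniform norm.

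Most of the work is done on the lattice $\LL=\eta\Z^d$. In the discrete case $\eta=1$. In the continuous case $1/\eta$ is a large integer, and \emph{no constant will depend on $\eta$}. We write $T^\eta$ for the thresholds defined with nearest-neighbour paths in $\LL$. For continuous $h$,
\begin{equation}\label{eq:mesh}
T^\eta_{a,r,n}(h)\to T_{a,r,n}(h),\qquad\eta\to0,
\end{equation}
and the same holds for $T^*$. Indeed, a lattice path can be interpolated linearly. Conversely, the vertices of the closed lattice cubes that meet an admissible continuous path form the trace of an admissible lattice path. It remains to use the uniform continuity of $h$ on compact sets.

\subsection{The block field}
Put $q=3d+5$. Until Section~\ref{sec:gap}, $\eps>0$ is sufficiently small, and $r$ is an integer such that
\begin{equation}\label{eq:adm}
\log r\le\eps^{-1},\qquad r^{-1}+\kappa(\sqrt r)\le\eps^{6q+18}.
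\end{equation}
We also set
\[
k=\bigl\lceil\exp(\eps^{-2q-5})\bigr\rceil,\qquad m=k^2 .
\]

Fix a smooth function $\chi\ge0$ supported in $(-1,1)^d$ with $\sum_{z\in\Z^d}\chi^2(x-z)=1$. Fix also a smooth function $\phi_0\colon\R^d\to[0,\frac\pi2]$ that equals $0$ on $B_1$ and $\frac\pi2$ outside $B_2$, and let $\phi(x)=\phi_0(x/m)$. Let $f_a$, $a\in r\Z^d$, be copies of $f$, independent of each other and of $f$. Define
\[
Z(x)=\sum_{a\in r\Z^d}\chi\Bigl(\frac{x-a}r\Bigr)f_a(x),\qquad
g=Z\cos\phi+f\sin\phi .
\]
Thus $g=w_*f+\sum_aw_af_a$ with non-negative deterministic weights, and $g=f$ outside $B_{2m}$. The vector $w(x)$ of all the weights has Euclidean length $1$, and $\|w(x)-w(y)\|_2\lesssim|x-y|/r$. We have
\begin{equation}\label{eq:covg}
\Ex\{g(x)g(y)\}=K(x-y)\,\langle w(x),w(y)\rangle .
\end{equation}
In particular, $g(x)$ has variance $1$. Note that $1-\langle w(x),w(y)\rangle=\frac12\|w(x)-w(y)\|_2^2$. Considering separately $|x-y|\le\sqrt r$ and $|x-y|>\sqrt r$, we see that the covariances of $f$ and $g$ differ everywhere by at most
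\begin{equation}\label{eq:Delta}
\Delta=C\eps^{6q+18}.
\end{equation}

We record two more properties. First, $|K(z)|<1$ for $z\ne0$, since otherwise $|K(jz)|=1$ for all integers $j$. By \eqref{eq:covg}, $g$ is therefore almost surely injective on $\LL$. Second, in the continuous case, Fernique's theorem shows that the $C^2$-norms of $f$, $Z$ and $g$ on unit cubes have uniformly sub-Gaussian tails. Hence
\begin{equation}\label{eq:sup}
\Ex\|h\|_{C^2(B_{3m})}\lesssim\sqrt{\log m},\qquad h\in\{f,Z,g\}.
\end{equation}
In the discrete case, \eqref{eq:sup} holds for the uniform norm.

\begin{theorem}\label{thm:ai}
Let $B(a,r)\subset B_{3m}$, let $n$ be any positive integer, and let $T=T^\eta_{a,r,n}$. Then, for every $\ell$,
\[
\PP\{T(f)\ge\ell+\eps\}\le\PP\{T(g)\ge\ell\}+e^{-1/\eps},
\]
and the same holds with $f$ and $g$ interchanged.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ai}]
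Let $V=\LL\cap B_{3m+n}$. The half-open cubes of the grid $\frac1m\Z^d$ split $\LL\cap B_{3m}$ into $N\le(7m^2)^d$ non-empty connected \emph{cells}. Mark one site in each cell. For $h\in\R^V$, let $\widehat h$ be equal on each cell to the value of $h$ at the marked site, and equal to $h$ outside $B_{3m}$. In the discrete case $\widehat h=h$. In the continuous case, \eqref{eq:sup} gives
\begin{equation}\label{eq:hat}
\PP\bigl\{\|h-\widehat h\|_\infty>\tfrac14\eps\bigr\}\lesssim\frac{\sqrt{\log m}}{\eps m},\qquad h\in\{f,g\}.
\end{equation}

Put $\ell'=\ell+\frac34\eps$. We construct a formula for the set $E=\{h\colon T(\widehat h)\ge\ell'\}$. Let $\Gamma_i$ be the union of the $i$-th cell and all components of $\{h\ge\ell'\}\cap(V\setminus B_{3m})$ adjacent to it. This set is connected and grows with $h$. The leaves of the formula will carry the closed increasing sets
\begin{gather*}
O_i=\{\widehat h\ge\ell'\text{ on the $i$-th cell}\},\\
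J_{ij}=\{\Gamma_i\cup\Gamma_j\text{ is connected}\},\qquad
W_{ij}=\{\diam(\Gamma_i\cup\Gamma_j)\ge n\}.
\end{gather*}
Each $O_i$ depends on one coordinate, at which both $f$ and $g$ are standard Gaussian. The sets $J_{ij}$ and $W_{ij}$ depend only on coordinates outside $B_{3m}$, where $f=g$. So the assumption on the leaves in Lemma~\ref{lem:comp} is met.

Define recursively
\[
E^0_{ij}=O_i\cap O_j\cap J_{ij},\qquad
E^{s+1}_{ij}=\bigcup_{l=1}^N\bigl(E^s_{il}\cap E^s_{lj}\bigr).
\]
Then $E^s_{ij}$ says that $i$ and $j$ are joined by a chain of at most $2^s$ links, each satisfying $E^0$. A path between two cells splits into pieces that go from one cell to the next, either directly or through $V\setminus B_{3m}$. Hence, for $s=\lceil\log_2N\rceil$, the set $E^s_{ij}$ says exactly that the cells $i$ and $j$ lie in the same component of $\{\widehat h\ge\ell'\}\cap V$. A component that contains a cell is the union of the sets $\Gamma_i$ over its cells. Therefore
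\[
E=\bigcup_{l,i,j}\bigl(E^s_{li}\cap E^s_{lj}\cap W_{ij}\bigr),
\]
where $l$ runs over the cells that meet $B(a,r)$.

Unfold the recursion into a tree. Each step adds $2$ to the depth and multiplies the number of leaves by $2N$. Thus
\[
D\lesssim\log m\lesssim\eps^{-2q-5},\qquad\log M\lesssim\log^2m\lesssim\eps^{-4q-10}.
\]
Lemma~\ref{lem:comp} with $t=\frac14\eps$ and with $\Delta$ from \eqref{eq:Delta} yields
\[
\PP\{T(\widehat f)\ge\ell+\tfrac34\eps\}\le\PP\{T(\widehat g)\ge\ell+\tfrac14\eps\}
+\exp\bigl(C\eps^{-4q-10}-c\eps^{-4q-11}\bigr).
\]
Together with \eqref{eq:hat}, this proves the first inequality for small $\eps$. The argument is symmetric in $f$ and $g$.
\end{proof}

\section{The remote part of the field}\label{sec:far}

In this section, $n$ is an arbitrary positive integer and $T=T^\eta_{0,r,n}$. Let $g'=Z\cos\phi+f'\sin\phi$, where $f'$ is one more independent copy of $f$.

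\begin{proposition}\label{prop:far}
We have $\Ex|T(g)-T(g')|\lesssim\eps^{q+2}$, uniformly in $n$.
\end{proposition}

If $h$ is injective on $\LL$, there is a unique site $S=S(h)$ with $T(h)=h(S)$. We call it the \emph{bottleneck}. It does not move under small perturbations of $h$, so the derivative of $T$ at $h$ is evaluation at $S$. We first show that the sites that can serve as a remote bottleneck are sparse.

\subsection{Counting special sites}
A \emph{peak} of $h$ is a pair $(Q,x)$, where $Q$ is a closed unit cube with integer vertices, $x\in Q\cap\LL$, and $h(x)\ge h(y)$ for all lattice neighbours $y$ of $x$ that lie in $Q$.

\begin{lemma}\label{lem:peaks}
For each $Q$, the expected number of peaks $(Q,x)$ of $g$ is at most $C$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:peaks}]
In the discrete case there are at most $2^d$ such peaks. Consider the continuous case. The relative interiors of the $j$-dimensional faces of $Q$ contain $O(\eta^{-j})$ sites. It suffices to show that, for $j\ge1$, each such site $x$ gives a peak with probability $O(\eta^j)$.

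Let $G\in\R^j$ be the gradient of $g$ at $x$ along the face. At a peak, Taylor's formula gives $|G|\lesssim\eta\|g\|_{C^2(Q)}$. Since $f(x)$ and $\nabla f(x)$ are uncorrelated and $\|w(x)\|_2=1$, the covariance matrix of $\nabla g(x)$ dominates that of $\nabla f(0)$. The latter is non-degenerate, for otherwise $f$ would be constant along a line, contrary to \eqref{eq:decay}. Thus the covariance matrix of $G$ and its inverse are bounded, and so is the density of $G$.

Write $g=g_1+g_2$, where $g_1=\Ex\{g\,|\,G\}$ and $g_2$ is independent of $G$. By the Gaussian regression formula, $\|g_1\|_{C^2(Q)}\lesssim|G|$. Hence $\Ex\|g_2\|^j_{C^2(Q)}\lesssim1$. For small $\eta$, it also follows that $|G|\lesssim\eta\|g_2\|_{C^2(Q)}$ at a peak. Conditioning on $g_2$, we see that this has probability $O(\eta^j)$.
\end{proof}

Let $h$ be injective on $\LL$. Denote by $\cC(x)$ the component of $\{h\ge h(x)\}$ that contains $x$. The components of $\cC(x)\setminus\{x\}$ are the \emph{branches} at $x$. Each of them is a component of $\{h>h(x)\}$ and contains a neighbour of $x$. We call $x$ \emph{special} if one of the following holds:
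\begin{itemize}
\item[(a)] at least two branches at $x$ have diameter at least $k$;
\item[(b)] $\diam\cC(x)\ge n>k$, and all branches at $x$ have diameter less than $n$.
\end{itemize}

\begin{lemma}\label{lem:bottle}
If $|S(h)|>r+k+1$, then $S(h)$ is special.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:bottle}]
An optimal path passes through $S$ and lies in $\cC(S)$. Hence $\diam\cC(S)\ge n$, and some branch meets $B_r$. This branch contains a neighbour of $S$, so its diameter exceeds $k$. Its diameter is less than $n$, since otherwise it would contain an admissible path on which $h>T(h)$. In particular, $n>k$. If another branch has diameter at least $k$, then (a) holds. Otherwise (b) holds.
\end{proof}

The next count is in the spirit of the argument of Burton and Keane \cite{BK}.

\begin{lemma}\label{lem:count}
For every $a\in\Z^d$, the expected number of special sites of $g$ in $B(a,2k)$ is at most $Ck^{d-1}$.
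\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $W=\LL\cap B(a,4k)$, and let $\mathcal N$ be the number of peaks $(Q,x)$ with $Q\subset B(a,4k)$. By Lemma~\ref{lem:peaks}, $\Ex\mathcal N\lesssim k^d$.

By a \emph{large cluster} we mean a component of $\{g\ge t\}\cap W$, for some $t$, of diameter at least $k$. A large cluster meets at least $k$ of the cubes $Q$, and its highest site in each of them gives a peak. Hence a family of pairwise disjoint large clusters has at most $\mathcal N/k$ members. We shall also use the following fact: if a connected set of diameter at least $k$ contains a site $y\in B(a,2k+1)$, then the component of $y$ in its intersection with $W$ has diameter at least $k$.

Let $x,y$ be two sites of type (b), with $g(x)<g(y)$. If $\cC(x)$ and $\cC(y)$ met, then $\cC(y)$ would lie in a branch at $x$, which is impossible. So the sets $\cC(x)$ with $x\in B(a,2k)$ of type (b) are disjoint. Each contains a large cluster, whence there are at most $\mathcal N/k$ of them.

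To count the sites of type (a), let $t$ decrease from $+\infty$, and follow the number of large clusters of $\{g\ge t\}\cap W$. It starts from zero, and sites are added one at a time. The number increases, and then only by one, when a large cluster appears that contains no earlier large cluster. Such clusters are pairwise disjoint. Hence the number increases at most $\mathcal N/k$ times, and so it decreases at most $\mathcal N/k$ times. But it decreases at $t=g(x)$ for each $x\in B(a,2k)$ of type (a).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:far}}
Since $g$ is not stationary, Lemma~\ref{lem:count} controls only spatial averages. We therefore average over the position of the cut-off. Let $\mathcal U=r\Z^d\cap B_k$, so that $\#\mathcal U\ge(k/r)^d$. Put
\[
g_u(x)=Z(x)\cos\phi(x-u)+f(x)\sin\phi(x-u),\qquad
\overline T=\frac1{\#\mathcal U}\sum_{u\in\mathcal U}T(g_u).
\]
The fields $g_u$ and $g$ agree outside $B_{3m}$, and $|\phi(x-u)-\phi(x)|\lesssim k/m=1/k$. By \eqref{eq:sup},
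\begin{equation}\label{eq:avg}
\Ex|\overline T-T(g)|\lesssim k^{-1}\sqrt{\log m}\le\eps^{q+2}.
\end{equation}

For $a\in r\Z^d$, let $\nu_a$ be the proportion of those $u\in\mathcal U$ for which $S(g_u)\in B(a,2r)$. A point lies in at most $5^d$ of these cubes, so $\sum_a\nu_a\le5^d$. The law of $(Z,f)$ is invariant under $r\Z^d$, and therefore $g_u$ has the law of $g(\,\cdot-u)$. If $|a|\ge m/2$, Lemmas~\ref{lem:bottle} and~\ref{lem:count} give
\begin{equation}\label{eq:deloc}
\begin{split}
\Ex\nu_a&\le\frac1{\#\mathcal U}\sum_{u\in\mathcal U}\PP\{g\text{ has a special site in }B(a-u,2r)\}\\
&\le C(r/k)^d\,k^{d-1}\le k^{-1/2}.
\end{split}
\end{equation}
The last inequality uses $\log r\le\eps^{-1}$.

On the finite set $\LL\cap B_{r+n}$, write $Z$ and $f$ as linear images of independent standard Gaussian vectors $\xi$ and $\zeta$. Each $g_u(x)$ is a linear functional of $(\xi,\zeta)$ of norm $1$, so $\overline T$ is a $1$-Lipschitz function of $(\xi,\zeta)$ in the Euclidean norm. Take independent copies $\xi',\zeta'$. For $\rho,\sigma\in[0,1]$, let $\xi^\rho=\rho\xi+\sqrt{1-\rho^2}\,\xi'$, define $\zeta^\sigma$ likewise, and put
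\[
H(\rho,\sigma)=\Ex\bigl\{\overline T(\xi,\zeta)\,\overline T(\xi^\rho,\zeta^\sigma)\bigr\}.
\]
Since $\Ex|\overline T(\xi,\zeta)-\overline T(\xi,\zeta')|^2=2\bigl(H(1,1)-H(1,0)\bigr)$, by \eqref{eq:avg} it suffices to prove that
\begin{equation}\label{eq:goal}
H(1,1)-H(1,0)\lesssim\eps^{2q+4}.
\end{equation}

Gaussian integration by parts gives
\[
\partial_\sigma H=\Ex\bigl\langle(\nabla_\zeta\overline T)(\xi,\zeta),(\nabla_\zeta\overline T)(\xi^\rho,\zeta^\sigma)\bigr\rangle,
\]
and a similar formula for $\partial_\rho H$. Both derivatives are thus at most $1$ in absolute value. Fix $\rho=1-\eps^{2q+4}$. Then
\begin{equation}\label{eq:detour}
H(1,1)-H(1,0)\le3\eps^{2q+4}+\int_0^\rho\partial_\sigma H(\rho,\sigma)\,{\rm d}\sigma .
\end{equation}

Let $U,U'$ be uniform in $\mathcal U$, independent of each other and of everything else. Let $S$ be the bottleneck of $g_U$ built from $(\xi,\zeta)$, and let $S'$ be that of $g_{U'}$ built from $(\xi^\rho,\zeta^\sigma)$. Then
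\[
\partial_\sigma H=\Ex\bigl\{\sin\phi(S-U)\,\sin\phi(S'-U')\,K(S-S')\bigr\}.
\]
The first factor vanishes unless $|S|>m-k$. If $|S|>m-k$ and $|S-S'|\le r$, then $S$ and $S'$ lie in a common cube $B(a,2r)$ with $a\in r\Z^d$ and $|a|\ge m/2$. Consequently,
\[
\partial_\sigma H\le\kappa(r)+\sum_{|a|\ge m/2}\Ex\bigl\{\nu_a(\xi,\zeta)\,\nu_a(\xi^\rho,\zeta^\sigma)\bigr\}.
\]
The Hermite expansion shows that each term of the sum is non-decreasing in $\sigma$. At $\sigma=\rho$, Nelson's hypercontractivity theorem \cite[Chapter~5]{J} bounds it by $\|\nu_a\|^2_{L^{1+\rho}}$. Using $0\le\nu_a\le1$ and \eqref{eq:deloc}, we get
\[
\|\nu_a\|^2_{L^{1+\rho}}\le(\Ex\nu_a)^{2/(1+\rho)}\le k^{-(1-\rho)/4}\,\Ex\nu_a\le e^{-1/(4\eps)}\,\Ex\nu_a .
\]
Hence $\partial_\sigma H\le\kappa(r)+5^de^{-1/(4\eps)}\lesssim\eps^{2q+4}$ for $0\le\sigma\le\rho$. Together with \eqref{eq:detour}, this proves \eqref{eq:goal} and the proposition. \qed

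\section{Sharpness. Proof of Theorems~\ref{thm:main} and~\ref{thm:density}}\label{sec:sharp}

Put
\[
\psi(r,n,\ell)=\PP\{T_{0,r,n}(f)\ge\ell\}.
\]
This function is non-increasing in $n$ and in $\ell$.

\subsection{Decision trees}
We recall the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. We include their proof, since our coordinates are not discrete.

\begin{lemma}\label{lem:osss}
Let $\omega=(\omega_i)$ be a finite family of independent random vectors, and let $F(\omega)$ be integrable. Suppose that an algorithm reads the $\omega_i$ one at a time, choosing each index from what it has read so far, and stops only when $F$ is determined. Let $\delta_i$ be the probability that it reads $\omega_i$. Then
\[
\Ex|F(\omega)-F(\omega')|\le\sum_i\delta_i\,\Ex|F(\omega)-F(\omega^{(i)})|,
\]
where $\omega'$ is an independent copy of $\omega$, and $\omega^{(i)}$ is $\omega$ with $\omega_i$ replaced by $\omega'_i$.
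\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:osss}]
Let $i_1,\dots,i_\tau$ be the indices read on the input $\omega$. Let $\omega^{[j]}$ agree with $\omega$ at $i_{j+1},\dots,i_\tau$, and with $\omega'$ elsewhere. Then $F(\omega^{[0]})=F(\omega)$ and $\omega^{[\tau]}=\omega'$. The first $j-1$ answers determine whether $j\le\tau$ and $i_j=i$. Given such answers, $(\omega^{[j-1]},\omega^{[j]})$ has the unconditional law of $(\omega,\omega^{(i)})$: the coordinates already read have been replaced by fresh ones, and those never read can be exchanged between $\omega$ and $\omega'$ without changing the law. It remains to sum the increments $|F(\omega^{[j-1]})-F(\omega^{[j]})|$ and take expectations.
\end{proof}

By averaging, the lemma also applies to an algorithm chosen at random independently of $\omega$.

\subsection{Making a small probability much smaller}

\begin{proposition}\label{prop:step}
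Let $\eps$ be sufficiently small, let $r$ satisfy \eqref{eq:adm}, and let $n\ge r$ and $n'\ge\eps^{-2}n$ be integers. Then, for every $\ell$,
\[
\psi(r,n,\ell)\le\eps^2\quad\Longrightarrow\quad\psi(r,n',\ell+6\eps)\le\eps^q .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By \eqref{eq:mesh}, we may take $\eta$ so small that
\[
\PP\{T^\eta_{0,r,n}(f)\ge\ell+\eps\}\le2\eps^2 .
\]
In the discrete case this holds with $\eta=1$. Let $\mathcal A=r\Z^d\cap B_{2m+r}$; the weight $w_a$ vanishes for $a\notin\mathcal A$. Put $\ell_1=\ell+2\eps$. By the stationarity of $f$ and Theorem~\ref{thm:ai},
\begin{equation}\label{eq:arm}
\PP\{T^\eta_{a,r,n}(g)\ge\ell_1\}\le3\eps^2,\qquad a\in\mathcal A .
\end{equation}

Let $V=\LL\cap B_{r+n'}$ and $T=T^\eta_{0,r,n'}(g)$. Fix $s\ge\ell_1$. We apply Lemma~\ref{lem:osss} to $F=(T-s)^+$, the coordinates being the restrictions to $V$ of $f$ and of the $f_a$, $a\in\mathcal A$.

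\smallskip\noindent\emph{The algorithm.}
Read $f$, and choose an integer $j\in[n'/4,n'/2)$ uniformly at random. To \emph{query} a site $x$ means to read all $f_a$ with $w_a(x)\ne0$; this determines $g(x)$. Query all sites of $\partial B_j$. Then, for as long as possible, query a new site of $V$ adjacent to an already queried site where $g\ge\ell_1$. In the end we know all components of $\{g\ge\ell_1\}\cap V$ that meet $\partial B_j$, and the values of $g$ on them. Since $r\le j<n'/2$, every path that meets $B_r$ and has diameter at least $n'$ meets $\partial B_j$. Thus $F$ is determined.

If $f_a$ is read, then a site $x$ with $|x-a|<r$ is queried. If, in addition, $\bigl||a|-j\bigr|\ge n+r$, then a neighbour of $x$ is joined to $\partial B_j$ in $\{g\ge\ell_1\}$. This neighbour lies in $B(a,r)$, so $T^\eta_{a,r,n}(g)\ge\ell_1$. By \eqref{eq:arm},
\[
\delta_a\le3\eps^2+C(n+r)/n'\lesssim\eps^2 .
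\]

\smallskip\noindent\emph{The effect of resampling.}
By Proposition~\ref{prop:far}, resampling $f$ changes $F$ by $O(\eps^{q+2})$ in $L^1$. For $f_a$ we use the rotation argument of Maurey and Pisier \cite{Pi}. Replace $f_a$ by $f_a\cos\tau+f_a'\sin\tau$, $0\le\tau\le\frac\pi2$, where $f_a'$ is an independent copy. For each $\tau$, this field and its $\tau$-derivative $\dot f_a$ are independent copies of $f$. The derivative of $F$ in $\tau$ is almost surely $\mathbf 1_{\{T>s\}}w_a(S)\dot f_a(S)$, where the threshold $T$ and its bottleneck $S$ are evaluated at time $\tau$. These are independent of $\dot f_a$, and their joint law does not depend on $\tau$. Hence
\[
\Ex|F(\omega)-F(\omega^{(a)})|\le\frac\pi2\,\Ex\bigl\{\mathbf 1_{\{T>s\}}w_a(S)\bigr\}.
\]
Since $\sum_aw_a\le2^d$, the sum of the right-hand sides over $a$ is at most $C\,\PP\{T>s\}$.

\smallskip\noindent\emph{The differential inequality.}
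By \eqref{eq:arm} with $a=0$, we have $\PP\{F=0\}\ge\frac12$, whence $\Ex|F(\omega)-F(\omega')|\ge\frac12\Ex F$. The function $\Lambda(s)=\Ex(T-s)^+$ is Lipschitz, and $\Lambda'(s)=-\PP\{T>s\}$ almost everywhere. Lemma~\ref{lem:osss} now gives
\[
\Lambda(s)\le C_1\eps^2\,\PP\{T>s\}+C_1\eps^{q+2},\qquad s\ge\ell_1 .
\]
In particular, $\Lambda(\ell_1)\le1$, and the function $\bigl(\Lambda(s)-C_1\eps^{q+2}\bigr)e^{s/(C_1\eps^2)}$ does not increase on $[\ell_1,\infty)$. Therefore
\[
\PP\{T\ge\ell+4\eps\}\le\frac{\Lambda(\ell_1+\eps)}\eps\le\frac{C_1\eps^{q+2}+e^{-1/(C_1\eps)}}\eps\lesssim\eps^{q+1}.
\]
A second application of Theorem~\ref{thm:ai} yields $\PP\{T^\eta_{0,r,n'}(f)\ge\ell+5\eps\}\le\eps^q$. In the continuous case, we finish by letting $\eta\to0$ and using \eqref{eq:mesh}.
\end{proof}

\subsection{Closing the gap between the two scales}\label{sec:gap}
We now let $\eps$ depend on $r$. In general, put $\eps(r)=(\log r)^{-2}$. Since $2(6q+18)=36d+96<100d$, assumption \eqref{eq:decay} implies \eqref{eq:adm} for all large $r$. If $\kappa(r)=O(r^{-\alpha})$, we may take instead $\eps(r)=r^{-b}$, where $0<(6q+18)b<\min(1,\alpha/2)$. With either choice, for large $r$ we have $\lceil\eps(r)^{-3}\rceil\le r$ and $\eps(r^2)\ge\eps(r)^2$. Also,
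\[
\Sigma(r):=6\sum_{i\ge0}\eps(2^ir)\to0,\qquad r\to\infty .
\]

\begin{lemma}\label{lem:gap}
For all sufficiently large $r$ and all $\ell$,
\[
\lim_{n\to\infty}\psi(r,n,\ell)<\eps(r)^2\quad\Longrightarrow\quad
\liminf_{R\to\infty}\psi\bigl(R,R,\ell+\Sigma(r)\bigr)=0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $r_0=r$ and $\ell_0=\ell$, and take any $n_0>r$ with $\psi(r,n_0,\ell)\le\eps(r)^2$. Writing $\eps_j=\eps(r_j)$, define
\[
r_{j+1}=\lceil\eps_j^{-3}\rceil r_j,\qquad n_{j+1}=\lceil\eps_j^{-2}\rceil n_j,\qquad\ell_{j+1}=\ell_j+6\eps_j .
\]
Since $r_j\ge2^jr$, we have $\ell_j\le\ell+\Sigma(r)$. The ratio $n_j/r_j$ at least halves at each step. Let $J$ be the first index with $n_J\le r_J$.

We claim that $\psi(r_j,n_j,\ell_j)\le\eps_j^2$ for $j\le J$. Suppose that this holds for some $j<J$. The cube $B_{r_{j+1}}$ is a union of $\lceil\eps_j^{-3}\rceil^d$ integer translates of $B_{r_j}$. By Proposition~\ref{prop:step} and the choice $q=3d+5$,
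\[
\psi(r_{j+1},n_{j+1},\ell_{j+1})\le\lceil\eps_j^{-3}\rceil^d\eps_j^q\le2^d\eps_j^5\le\eps_j^4\le\eps_{j+1}^2 .
\]
The last inequality holds because $r_{j+1}\le r_j^2$. This proves the claim.

As $n_J\le r_J$, we conclude that $\psi(r_J,r_J,\ell+\Sigma(r))\le\eps(r_J)^2$. Finally, $r_J\ge n_J\ge n_0$, and $n_0$ can be taken arbitrarily large.
\end{proof}

\subsection{The rate of decay}
The last step is a standard renormalization, with scales of the kind used by Popov and Teixeira \cite{PoT}.

\begin{lemma}\label{lem:renorm}
If $\liminf_{R\to\infty}\psi(R,R,\ell)=0$, then the conclusions of Theorem~\ref{thm:main} hold at every level $\ell'>\ell$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:renorm}]
Let $\Omega(R)$ be $\log^2R$ or $R^\beta$, according to the bound we are proving. For large $R$ we have $\Omega(2R)\le2\Omega(R)$. Starting from a large integer $R_0$ and $\ell_0=\ell$, define
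\[
t_j=(\log R_j)^{-2},\qquad R_{j+1}=2R_j+\lceil t_jR_j\rceil,\qquad\ell_{j+1}=\ell_j+4t_j .
\]
Then $\sum_jt_j\lesssim1/\log R_0$. If $R_0$ is large, it follows that $\ell_j<\ell'$, $R_{j+1}\le3R_j$ and $2^jR_0\le R_j\le C2^jR_0$ for all $j$. Let $p_j=\PP\{T^*_{0,R_j}(f)\ge\ell_j\}$.

Cover $B_{R_{j+1}}$ by cubes $B(a,R_j)$ with $|a|\le R_{j+1}-R_j$, and cover $\partial B_{2R_{j+1}}$ by cubes $B(a',R_j)$ with $|a'|=2R_{j+1}+R_j$. We can use integer centres, and a number of cubes bounded in terms of $d$. If $T^*_{0,R_{j+1}}\ge\ell_{j+1}$, then for some pair $a,a'$ both $T^*_{a,R_j}$ and $T^*_{a',R_j}$ are at least $\ell_{j+1}$. The distance between $B(a,2R_j)$ and $B(a',2R_j)$ is at least $R_{j+1}-2R_j\ge t_jR_j$. Apply Corollary~\ref{cor:dec} with $t=t_j$ to the two lattice thresholds at the level $\ell_j+3t_j$, and in the continuous case let $\eta\to0$. We get
\[
p_{j+1}\le C_0\Bigl(p_j^2+\exp\Bigl(-\frac{t_j^2}{8\kappa(t_jR_j)}\Bigr)\Bigr)
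\le C_0\bigl(p_j^2+e^{-2\Omega(R_{j+1})}\bigr),
\]
with $C_0=C_0(d)$. The second inequality holds for large $R_0$ by the assumed decay of $\kappa$.

Since $p_0\le\psi(R_0,R_0,\ell)$, we can choose $R_0$ so that, in addition, $2C_0p_0\le e^{-1}$. Put $\lambda_j=\Omega(2^jR_0)/\Omega(R_0)$. Then $\lambda_0=1$, $\lambda_{j+1}\le2\lambda_j$ and $\lambda_j\le\Omega(R_j)$. If $2C_0p_j\le e^{-\lambda_j}$, then
\[
2C_0p_{j+1}\le\tfrac12e^{-2\lambda_j}+2C_0^2e^{-2\Omega(R_{j+1})}\le e^{-\lambda_{j+1}} .
\]
By induction, $p_j\le e^{-c\,\Omega(R_j)}$ for all $j$, with $c>0$ depending on $R_0$.

Now let $R_j\le R<R_{j+1}$. Any two points of a component of $\{f\ge\ell'\}$ are joined by a path in $\{f>\ell_j\}$. Covering $B_R$ by a bounded number of cubes $B(a,R_j)\subset B_R$, we obtain $p(R,\ell')\lesssim p_j$, and the lemma follows.
\end{proof}

\subsection{End of the proofs}
For $\ell_1<\ell_2$ and every positive integer $r$, we have
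\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\psi(r,n,\ell_2)\le r^d\,\theta(\ell_1).
\end{equation}
Indeed, fix $\ell'\in(\ell_1,\ell_2)$. If $T_{0,r,n}(f)\ge\ell_2$ for all $n$, then $\{f\ge\ell'\}$ contains paths of arbitrarily large diameter that meet $B_r$. The compact set $\{f\ge\ell'\}\cap B_r$ is covered by finitely many components of $\{f>\ell_1\}$, so one of these is unbounded. Since $B_r$ is a union of $r^d$ integer translates of $B_1$, we get \eqref{eq:limit}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\ell_c<\ell_1<\ell_2<\ell$, and take $r$ so large that Lemma~\ref{lem:gap} applies and $\ell_2+\Sigma(r)<\ell$. Since $\theta(\ell_1)=0$, the limit in \eqref{eq:limit} vanishes. It remains to apply Lemma~\ref{lem:gap} at the level $\ell_2$, and then Lemma~\ref{lem:renorm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We use $\eps(r)=r^{-b}$, so that $\Sigma(r)\lesssim r^{-b}$. Let $\delta=\ell_c-\ell\in(0,1]$ and $r=\lceil C_2\delta^{-1/b}\rceil$. Choose the constant $C_2$ so large that Lemma~\ref{lem:gap} applies and $\Sigma(r)\le\frac13\delta$.

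Suppose that $r^d\theta(\ell)<r^{-2b}$. By \eqref{eq:limit}, the assumption of Lemma~\ref{lem:gap} holds at the level $\ell+\frac13\delta$. Lemma~\ref{lem:renorm} then shows that $\theta(\ell')\le p(R,\ell')\to0$ for every $\ell'>\ell+\frac23\delta$, which contradicts the definition of $\ell_c$. Hence
\[
\theta(\ell)\ge r^{-d-2b}\ge c\,\delta^{\,2+d/b}. \qedhere
\]
\end{proof}

\end{document}
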